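\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\V{\mathcal{V}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\Sch{\mathcal{S}}
\def\Dir{\mathcal{D}}
\def\LL{\mathcal{L}}
\def\KK{\mathcal{K}}
\def\MM{\mathfrak{M}}
\def\gau{\mathfrak{g}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Tr{\operatorname{Tr}}
\def\ind{\operatorname{ind}}
\def\vol{\mathrm{vol}}
\def\YM{\mathrm{YM}}
\def\Hilb{\mathrm{Hilb}}
\def\Mat{\mathrm{M}}
\def\prt#1{\textup{(}\textit{#1}\textup{)}}

\begin{document}
\title[Instantons on Quantum Tori]{Yang--Mills Minima and Their Gauge Orbits\\
on Quantum Four-Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every vector bundle over an irrational quantum $4$-torus
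carries an instanton, so that the Yang--Mills functional attains its
topological lower bound, and that the minima form a compact space modulo gauge
transformations. Both statements fail on the classical torus. If no minimum is
reducible, which is the generic situation for primitive $K$-classes, the space
of gauge orbits is homeomorphic to the product of a $4$-torus and a Hilbert
scheme of points on an abelian surface. The main step is an a priori estimate.
It says that the curvature of an instanton can be large only if the deformation
matrix is close to a rational matrix with a small denominator.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we shall solve the Yang--Mills minimization problem for irrational
quantum tori of dimension four. We shall prove that the minimum is attained on
every vector bundle, compute its value, and study the set of minima modulo gauge
transformations.

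Gauge transformations of a quantum principal bundle were described by
\DJ ur\dj evi\'c \cite{dj} through a coalgebra, which decomposes into the
endomorphism algebras of the associated vector bundles. His paper closes with
the transformation rules for connections and curvature, and the algebraic side
of the theory is still being developed \cite{bh,han}. Such rules are the
starting point of a gauge theory, whose basic objects are the spaces of gauge
orbits of solutions of the field equations. To understand these spaces one needs
existence and compactness theorems. The classical proofs \cite{u,dk} are carried
out in small balls, which a quantum space does not have. We take up this
question for one vector bundle at a time. All hermitian connections are allowed,
and all unitary endomorphisms are gauge transformations.

In this form the problem was posed by Connes and Rieffel \cite{cr}. They solved
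it for quantum $2$-tori, where every minimum has constant curvature. In higher
dimensions the bundles with constant curvature are known \cite{r,as}. In
dimension four they are exactly the bundles whose charge $\kappa$, an integer
defined below, vanishes. Nekrasov and Schwarz \cite{ns} discovered, by an
explicit construction, that making $\R^4$ noncommutative removes the small
instantons. The same phenomenon has been expected for quantum tori, on the
grounds of matrix theory and string theory \cite{cds,ans,sw,ks}. The Nahm
transform for these tori was constructed in \cite{ans}, and instantons on toric
deformations of $4$-manifolds were studied in \cite{bls}. We know of no earlier
proof of existence or compactness for general bundles over quantum $4$-tori.

The next section fixes the notation. Section~3 is devoted to a quantum
counterpart of Uhlenbeck's gauge fixing theorem. Instead of localizing in the
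base we localize in the spectrum of the covariant derivatives. This gives, for
every connection, a controlled finite system of generating sections.

In Section~4 we prove the main estimate. For an instanton with curvature $F$ on
the torus with deformation matrix $\theta$, there is an integer $1\le q\le C$
such that
$$ \|F\|\,\max_{j,l}\bigl|e^{2\pi iq\theta_{jl}}-1\bigr|\le C. $$
Here $C$ depends only on bounds for the metric and the topological data. The
reason is that a concentration of curvature produces an approximate
finite-dimensional representation of the base algebra. Thus an instanton can
shrink only to a point, and an irrational torus has no points. The proof uses
Green operator identities which come from the reciprocity theorems for the ADHM
and Nahm transforms \cite{cg,bvb}. It ends with a determinant argument familiar
from almost commuting matrices \cite{el}.

In Section~5 we deduce that the space of gauge orbits of minima is compact and
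non-empty, for every bundle and every irrational $\theta$
(Theorem~\ref{thm:main}). The instantons are obtained as limits of classical
ones, of unbounded rank, which live on rational tori. These are supplied by
theorems of Donaldson, Mukai and Yoshioka.

In the last section we assume that no minimum is reducible. We prove that the
space of gauge orbits is then a manifold of dimension $4|\kappa|+4$,
homeomorphic to $\mathbb{T}^4\times\Hilb^{|\kappa|}(\mathbb{T}^4)$
(Theorem~\ref{thm:moduli}). The assumption holds for primitive $K$-classes and
generic parameters. When reducible minima are present, we do not describe the
singularities of this space.

\section{Connections on Quantum Tori}

\subsection{The Yang--Mills Functional}

Let $t=(\theta,L)$, where $\theta$ is a real antisymmetric $4\times4$ matrix and
$L\in GL_4(\R)$. We call $\theta$ rational if all its entries are rational, and
irrational otherwise. The quantum torus is represented by the *-algebra
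$\V=\V_t$ of series $x=\sum_{k\in\Z^4}x_ku_k$ with rapidly decreasing
coefficients, where
$$ u_ku_l=e^{\pi i\theta(k,l)}u_{k+l},\qquad u_k^*=u_{-k}. $$
It has a trace $\tau(x)=x_0$ and derivations $\delta_ju_k=i(Lk)_ju_k$. We regard
$\delta_1,\dots,\delta_4$ as an oriented orthonormal frame, so that $L$
describes an arbitrary flat metric. Its volume is $\vol=(2\pi)^4/|\det L|$.

A hermitian vector bundle is a right module $\E=p\V^n$, where $p\in\Mat_n(\V)$
is a non-zero projection. Its endomorphism algebra is $\G=p\Mat_n(\V)p$. For the
bundles associated to a quantum principal bundle and to irreducible
representations, these algebras are the summands of the gauge coalgebra of
\cite{dj}. We extend $\tau$ by the ordinary matrix trace, and put $r=\tau(p)$.
Let $\HH$ be the completion of $\E$ for the scalar product
$\langle\xi,\eta\rangle=\tau(\xi^*\eta)$. The algebra $\G$ carries the operator
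norm of $\HH$.

A connection is a system of operators $\nabla_j=p\delta_j+a_j$ on $\E$, with
$a_j=-a_j^*\in\G$. The unitary elements of $\G$ act on connections by
conjugation. We put
$$ F_{jl}=[\nabla_j,\nabla_l]\in\G,\qquad D_jx=[\nabla_j,x],\qquad
\Box=\sum_jD_j^2. $$
The $D_j$ are derivations of $\G$, and $\tau D_j=0$. For a word $I$ in the
letters $1,\dots,4$ we write $\nabla_I$, $D_I$ for the corresponding products.
For $\G$-valued $2$-forms we use the norms
$$ \|F\|=\max_{j,l}\|F_{jl}\|,\qquad
\|F\|_2^2=\sum_{j<l}\tau(F_{jl}^*F_{jl}). $$
The Yang--Mills functional is $\YM(\nabla)=\|F\|_2^2$.

We identify $4$-forms with their coefficients. The Chern numbers $r$, $\tau(F)$
and $\tau(F\wedge F)$ do not depend on the connection \cite{c}. They determine
the class of $\E$ in $K_0(\V)$, by Elliott's theorem \cite{e}. For irrational
$\theta$ this class determines $\E$, by Rieffel's cancellation theorem \cite{r}.
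Hence, \emph{for irrational $\theta$, two bundles with the same Chern numbers
are unitarily isomorphic}. We define the charge of $\E$ by
$$ \kappa=\frac{\vol}{8\pi^2}\Bigl(r\,\tau(F\wedge F)-\tau(F)\wedge\tau(F)\Bigr).
$$
Let $F^\pm$ be the self-dual and anti-self-dual parts of $F$, and let
$F_0=F-\tau(F)/r$.

\begin{lem}\label{lem:energy} We have
\begin{gather*}
\|F_0^-\|_2^2-\|F_0^+\|_2^2=\frac{8\pi^2\kappa}{r\,\vol},\\
\YM(\nabla)=\frac1r\Bigl(\sum_{j<l}|\tau(F_{jl})|^2
+\frac{8\pi^2\kappa}{\vol}\Bigr)+2\|F_0^+\|_2^2.
\end{gather*}
\end{lem}

\begin{proof}
The components of $F_0$ are skew-adjoint, so both sides of the first equality
are equal to $\tau(F_0\wedge F_0)$. The second equality follows from the
orthogonal decomposition $F=\tau(F)/r+F_0^++F_0^-$.
\end{proof}

We call $\nabla$ an \emph{instanton} if $F^+$ is scalar, that is, if $F_0^+=0$.
Reversing the orientation preserves $\YM$ and changes the sign of $\kappa$. It
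is therefore enough to consider $\kappa\ge0$. If an instanton exists, then the
minima of $\YM$ are exactly the instantons.

\subsection{Dependence on the Parameters}

Matrices of a given size over $\V_t$ form a Fr\'echet space $\Sch$ which does
not depend on $t$. Its topology is given by the norms
$|x|_s=\sum_k(1+|k|)^s\|x_k\|$, where $s=0,1,2,\dots$ For every $\theta$ we have
\begin{equation}\label{norms}
\|x\|\le|x|_0,\qquad |xy|_s\le|x|_s|y|_s,\qquad |x^m|_s\le m^s|x|_s|x|_0^{m-1}.
\end{equation}
In each norm the product is jointly continuous in $(\theta,x,y)$. A set bounded
for $|\cdot|_{s+1}$ is precompact for $|\cdot|_s$. In particular, a set on which
all the operator norms $\|\delta_Ix\|$ are bounded is relatively compact in
$\Sch$. Convergence of connections will mean convergence of $t$, $p$ and the
$a_j$. The Chern numbers are continuous for this convergence.

\begin{lem}\label{lem:deform}
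\prt{i} A projection $p$ over $\V_{t_0}$ extends to a continuous family of
projections $p_t$ over $\V_t$, defined near $t_0$ and depending only on
$\theta$.

\smallskip
\prt{ii} Let $t_n\to t_0$, and let $p_n\to p$ and $p'_n\to p'$ be projections
over $\V_{t_n}$. Suppose that $v^*v=p$ and $vv^*=p'$ over $\V_{t_0}$. Then for
large $n$ there are $v_n\to v$ with $v_n^*v_n=p_n$ and $v_nv_n^*=p'_n$.
\end{lem}

\begin{proof}
By \eqref{norms}, the binomial series for $(1+x)^{-1/2}$ converges in $\Sch$
when $|x|_0<1$. Using the deformed products, we put
$$ p_t=\tfrac12+(p-\tfrac12)\bigl(1+4(p^2-p)\bigr)^{-1/2},\qquad
v_n=y_n(1-p_n+y_n^*y_n)^{-1/2}, $$
where $y_n=p'_nvp_n$. Then $v_nv_n^*$ is a subprojection of $p'_n$ close to it,
and hence equal to it.
\end{proof}

The operator $\nabla_j$ is the restriction to $\E$ of
\begin{equation}\label{extend}
\delta_j+\tilde a_j,\qquad \tilde a_j=a_j+(2p-1)\delta_j(p),
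\end{equation}
which commutes with $p$. Multiplications by elements of $\Sch$ are bounded on
all Sobolev spaces. Therefore the elliptic theory of a flat torus, which uses
only Fourier series, applies here. In particular $-\sum\nabla_j^2$ is
essentially self-adjoint with compact resolvent, and $\E$ is the common domain
of the powers of its closure. The Dyson series shows that the parallel
transports
$$ U(s)=\exp\Bigl(\sum_js_j\nabla_j\Bigr),\qquad s\in\R^4, $$
are unitaries which preserve $\E$, normalize $\G$, and act smoothly on both.

\section{Gauge Fixing}

Let $\nabla$ be an arbitrary connection. For $z\in\R^4$ and $k\in\Z^4$ we put
$$ X_j^z=z_j-i\nabla_j,\qquad \Delta_z=\sum_j(X_j^z)^2,\qquad R_k\xi=\xi u_k. $$
The $R_k$ are unitaries, and the Leibniz rule reads
\begin{equation}\label{shift}
R_k^*X_j^zR_k=X_j^{z+Lk}.
\end{equation}
Let us fix an even smooth function $b\ge0$ on $\R^4$, supported in the unit
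ball, with $\int b^2=1$. Given a scale $\rho>0$, we put
$b_\rho(s)=\rho^2b(\rho s)$ and define self-adjoint operators
$$ W_z=(2\pi)^{-2}\int b_\rho(s)\,e^{is\cdot z}U(s)\,ds. $$
For every bounded operator $x$ the Plancherel theorem gives, in the weak sense,
\begin{equation}\label{planch}
\int W_z\,x\,W_z\,dz=\int b_\rho(s)^2\,U(s)^*xU(s)\,ds.
\end{equation}
Let $\Omega=L[0,1]^4$ and $A=\int_\Omega W_z^2\,dz$. From \eqref{shift} and
\eqref{planch} we obtain
\begin{equation}\label{frame}
\sum_kR_k^*AR_k=1,\qquad \Tr A=r.
\end{equation}
To see the second equality, let $e_1,\dots,e_n$ be the columns of $p$. The
vectors $R_ke_i$ are the projections to $\HH$ of an orthonormal basis of the
completion of $\V^n$. Hence
$\Tr A=\sum_{i,k}\langle R_ke_i,AR_ke_i\rangle=\sum_i\|e_i\|^2=r$.

\begin{lem}\label{lem:weyl}
The operator $\Delta_z$ has at most $Cr(1+\lambda)^2$ eigenvalues in
$[0,\lambda]$, counted with multiplicity. Here $C$ depends only on bounds for
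$\|L\|$ and $\|L^{-1}\|$.
\end{lem}

\begin{proof}
Replacing $\nabla$ by $\nabla+iz$, it is enough to consider $\Delta_0$. Let
$\xi$ be a unit eigenvector with eigenvalue at most $\lambda$. For $z\in\Omega$
we have
$$ \|e^{is\cdot z}U(s)\xi-\xi\|\le|s|\,(\lambda^{1/2}+2\|L\|). $$
With $\rho=2(\lambda^{1/2}+2\|L\|)$ this is at most $1/2$ on the support of
$b_\rho$. Hence $\|W_z\xi\|\ge\frac12(2\pi\rho)^{-2}\int b$, and
$\langle\xi,A\xi\rangle\ge C^{-1}\rho^{-4}$. We sum over an orthonormal system
of such eigenvectors and use \eqref{frame}.
\end{proof}

\begin{lem}\label{lem:window}
Suppose that $\|D_IF\|\le K_{|I|}\rho^{|I|+2}$ for all $I$. Then, for
$\zeta\in\E$,
$$ \|X_I^zW_z\zeta\|\le C\rho^{|I|-2}\|\zeta\|,\qquad
\int\|X_I^zW_z\zeta\|^2dz\le C\rho^{2|I|}\|\zeta\|^2, $$
where $C$ depends only on $|I|$ and on the numbers $K_m$.
\end{lem}

\begin{proof}
Replacing $L$ and $\nabla$ by $L/\rho$ and $\nabla/\rho$, we may assume that
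$\rho=1$. For $x\in\G$ let us write $x(s)=U(s)xU(s)^*$. Differentiation along
rays and Duhamel's formula give
\begin{align*}
U(s)\nabla_jU(s)^*&=\nabla_j+h_j(s),&
h_j(s)&=\sum_l\int_0^1s_lF_{lj}(\lambda s)\,d\lambda,\\
\partial_jU(s)&=\bigl(\nabla_j+c_j(s)\bigr)U(s),&
c_j(s)&=\int_0^1h_j(\lambda s)\,d\lambda.
\end{align*}
It follows that
$$ D_j\bigl(x(s)\bigr)=(D_jx)(s)-[h_j(s),x(s)],\qquad
\partial_j\bigl(x(s)\bigr)=D_j\bigl(x(s)\bigr)+[c_j(s),x(s)]. $$
By induction, every mixed derivative of $c_j$ with respect to the $D_l$ and the
$\partial_l$ is a finite sum of integrals, over unit cubes, of products of
transported elements $D_IF_{kl}$ with polynomial coefficients. So all these
derivatives are bounded on the unit ball in terms of the $K_m$.

For a smooth $\G$-valued function $f$ supported in the unit ball, integration by
parts gives
$$ iX_j^z\int f\,e^{is\cdot z}U\,ds
=\int(D_jf-\partial_jf-fc_j)\,e^{is\cdot z}U\,ds. $$
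Consequently $X_I^zW_z=\int f_I\,e^{is\cdot z}U\,ds$, where $f_I$ does not
depend on $z$, is supported in the unit ball, and satisfies $\|f_I(s)\|\le C$.
This proves the first estimate, and the Plancherel theorem gives the second.
\end{proof}

\begin{pro}\label{pro:gauge}
Let us consider a sequence of bundles with connections over $\V_{t_n}$, where
$t_n\to t_0$. Suppose that $r$ and each $\|D_IF\|$ are bounded along the
sequence. Then a subsequence is unitarily isomorphic to a convergent sequence
$(p_n\V_{t_n}^N,\,p_n\delta+a_n)$, with $N$ fixed.
\end{pro}

\begin{proof}
We take $\rho=1$ and omit the index $n$. All constants will be independent of
it. By Lemma~\ref{lem:window}, $\|\nabla_IW_z\|\le C_I$ for $z\in\Omega$. Taking
adjoints and integrating over $\Omega$, we get
$\|A^{1/2}\nabla_I\eta\|\le C_I\|\eta\|$ for $\eta\in\E$. Therefore $A^{1/2}$
maps $\HH$ into $\E$, and
$$ \|\nabla_IA^{1/2}\|\le C_I,\qquad A\le C(1+\Delta_0)^{-8}. $$
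Let $\xi_1,\xi_2,\dots$ be the non-zero images under $A^{1/2}$ of an orthonormal
basis of eigenvectors of $A$, in the order of decreasing eigenvalues. By
Lemma~\ref{lem:weyl} and the minimax principle,
$$ A=\sum_i\xi_i\langle\xi_i,\cdot\,\rangle,\qquad \|\xi_i\|^2\le Ci^{-4},\qquad
\|\nabla_I\xi_i\|\le C_I. $$

For $\xi\in\E$ the $k$-th Fourier coefficient of $\xi^*\xi$ is bounded by
$\|\xi\|^2$. By the Leibniz rule it is also bounded by
$C(1+|k|)^{-10}\sum_{|I|\le10}\|\nabla_I\xi\|^2$. We take the geometric mean of
these bounds and sum over $k$. This shows that
$\|\xi_i\xi_i^*\|=\|\xi_i^*\xi_i\|\le Ci^{-2}$, and that each $\nabla_I\xi_i$ is
bounded in the operator norm of columns over $\V$.

Next, $\sum_kR_k^*\xi\,\langle\xi,R_k\eta\rangle=\xi\xi^*\eta$. Hence
\eqref{frame} says that $\sum_i\xi_i\xi_i^*=1$ in $\G$. We can therefore choose
$N$, independent of $n$, such that
$$ \tfrac12\le h=\sum_{i\le N}\xi_i\xi_i^*\le1. $$
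The derivatives $D_Ih$ are bounded. So are those of $h^{-1/2}$, by the binomial
series in $1-h$. Let $\eta$ be the matrix with columns $h^{-1/2}\xi_i$, $i\le N$.
Then $\eta^*$ maps $\E$ unitarily onto $p'\V^N$, where $p'=\eta^*\eta$, and it
carries $\nabla_j$ to $p'\delta_j+\eta^*(\nabla_j\eta)p'$. All derivatives of
these coefficients are bounded in norm. So a subsequence converges in $\Sch$.
\end{proof}

\section{The Curvature Estimate}

Throughout this section $\nabla$ is an instanton. The matrix $\theta$ is
arbitrary.

\subsection{Derivatives of the Curvature}

\begin{lem}\label{lem:bern}
There are universal constants $K_m$ such that
$\|D_IF\|\le K_{|I|}\|F\|^{1+|I|/2}$.
\end{lem}

\begin{proof}
We use Bernstein's method, with states in place of points. By rescaling we may
assume that $\|F\|=1$. Since $F^+$ is scalar, the Bianchi identity implies
$\sum_jD_jF_{jl}=0$, and then $\Box F_{kl}=2\sum_j[F_{jk},F_{jl}]$. Since
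$[D_j,D_l]x=[F_{jl},x]$, it follows that $\Box D_IF_{kl}$ is a universal linear
combination of products of components of $D_JF$ and $D_{J'}F$, with
$|J|+|J'|=|I|$. Let us put
$$ y_m=\sum_{|I|=m}\sum_{k,l}(D_IF_{kl})^*(D_IF_{kl}),\qquad
N_m=\|y_m\|^{1/2}. $$
The Leibniz rule gives
$\Box y_m\ge2y_{m+1}-C\sum_{i+j=m}N_iN_jN_m$.

Suppose that $m\ge1$ and that $N_0,\dots,N_{m-1}$ are bounded by universal
constants. Then, for a universal $C_1>0$,
$$ \Box y_m\ge-C_1(1+N_m^2),\qquad \Box y_{m-1}\ge2y_m-C_1. $$
Let $y=y_m+C_1y_{m-1}$, and let $\varphi$ be a state with $\varphi(y)=\|y\|$.
Then $\varphi(y_m)\ge N_m^2-C$. The function $s\mapsto\varphi(U(s)yU(s)^*)$ has
a maximum at the origin, and hence
$$ 0\ge\varphi(\Box y)\ge-C_1(1+N_m^2)+2C_1(N_m^2-C)-C_1^2. $$
This bounds $N_m$.
\end{proof}

\subsection{The Dirac Family}

Let us now fix a number $K$ and assume that
\begin{equation}\label{bounds}
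\|L\|,\ \|L^{-1}\|,\ r,\ \|F^+\|,\ |\tau(F\wedge F)|\ \le K.
\end{equation}
Until the end of the section, $c$ and $C$ denote positive constants depending
only on $K$.

Let $\sigma_1,\dots,\sigma_4$ be the quaternions
$1,\mathbf{i},\mathbf{j},-\mathbf{k}$, viewed as unitary $2\times2$ matrices.
For $j\ne l$, the products $\sigma_j^*\sigma_l$ are the components of a
self-dual form, and the products $\sigma_j\sigma_l^*$ are the components of an
anti-self-dual form. The letter $\beta$ will denote one of the three
anti-self-dual forms $e_{12}-e_{34}$, $e_{13}-e_{42}$, $e_{14}-e_{23}$. For a
$2$-form $S$ we write $S_\beta=\sum_{j<l}\beta_{jl}S_{jl}$.

The Dirac operators $\Dir_z=\sum_jX_j^z\otimes\sigma_j$ act in
$\HH\otimes\mathbb{C}^2$. By the index theorem of Connes \cite{c},
$$ |\ind\Dir_z|=\frac{\vol}{8\pi^2}\,|\tau(F\wedge F)|\le C. $$
Since $F^+$ is scalar, we have
$$ \Dir_z^*\Dir_z=\Delta_z\otimes1-\sum_{j<l}F_{jl}\otimes\sigma_j^*\sigma_l
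=\Delta_z\otimes1+1\otimes\gamma, $$
where $\gamma$ is a constant hermitian matrix. We put $m=1+\|\gamma\|\le C$ and
$$ G_z=(\Delta_z+m)^{-1},\qquad T_z=1-\sum_jX_j^zG_zX_j^z,\qquad
S^z_{jl}=X_j^zG_zX_l^z-X_l^zG_zX_j^z. $$
These operators are bounded, because $X_j^zG_z^{1/2}$ is a contraction. They
preserve $\E$ and depend smoothly on $z$. From now on
$\partial_j=\partial/\partial z_j$.

\begin{lem}\label{lem:green}
\prt{i} We have $T_z\ge0$, $\Tr T_z^3\le C$, and
$$ |\langle\eta,S^z_\beta\xi\rangle|\le C\|T_z^{1/2}\eta\|\,\|T_z^{1/2}\xi\|. $$

\prt{ii} The Green operators satisfy
\begin{align}
\sum_j\partial_j^2G_z&=-8\,G_zT_zG_z,\label{lap}\\
\sum_{j,l}\beta_{jl}\,\partial_j(G_zX_l^z)&=-2\,G_zS^z_\beta.\label{curl}
\end{align}

\prt{iii} For every $\Lambda>0$ we have
$\int_{|z|\le\Lambda}G_z\,dz\le\pi^2\Lambda^2$.
\end{lem}

\begin{proof}
Let $B=\Dir_z(G_z^{1/2}\otimes1)$. Then $1-B^*B=G_z\otimes(m-\gamma)\ge0$, and so
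$$ P=1-BB^*=T_z\otimes1-\sum_{j<l}S^z_{jl}\otimes\sigma_j\sigma_l^* $$
is positive. The operators $B^*B$ and $BB^*$ are unitarily equivalent on the
complements of their kernels. Together with Lemma~\ref{lem:weyl} this gives
$$ \Tr P^3=\Tr(1-B^*B)^3-\ind\Dir_z\le C. $$
Let us view $P$ as a $2\times2$ matrix of operators. Then $2T_z=P_{11}+P_{22}$,
and $S^z_\beta$ is a fixed linear combination of the entries $P_{ab}$. Statement
\prt{i} now follows from the triangle inequality for the Schatten norm, and from
the Cauchy--Schwarz inequality for $P$.

We have $\partial_jG_z=-2G_zX_j^zG_z$ and $\partial_jX_l^z=\delta_{jl}$. This
gives \eqref{curl}, and also
$$ \partial_j^2G_z=8\,G_zX_j^zG_zX_j^zG_z-2\,G_z^2. $$
Summing over the four values of $j$ we obtain \eqref{lap}.

To prove \prt{iii}, let us write $\Delta_z+m=|z|^2+H_z$, where
$H_z=2\sum_jz_jX_j^0+\Delta_0+m$. On $\E$ we have
\begin{equation}\label{expand}
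G_z=|z|^{-2}(1-G_zH_z)=|z|^{-2}-|z|^{-4}H_z+|z|^{-4}H_zG_zH_z.
\end{equation}
Let $\eta\in\E$. The first expression shows that $G_z\eta\to0$ as
$|z|\to\infty$, and the same holds for $X_j^0\eta$. The second then shows that
$|z|^2\langle\eta,G_z\eta\rangle\to\|\eta\|^2$. By \eqref{lap}, the non-negative
function $\langle\eta,G_z\eta\rangle$ is superharmonic on $\R^4$. Its mean
$g(\varrho)$ over the sphere of radius $\varrho$ is therefore a non-negative
concave function of $\varrho^{-2}$. Hence $\varrho^2g(\varrho)$ increases with
$\varrho$, and $g(\varrho)\le\varrho^{-2}\|\eta\|^2$. Integration in $\varrho$
completes the proof.
\end{proof}

Let $\chi\colon[0,\infty)\to[0,1]$ be a fixed smooth function, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. We put
$\chi_\Lambda(\varrho)=\chi(\varrho/\Lambda)$ and introduce the averages
$$ \overline T_w=\Lambda^{-4}\int\chi_\Lambda(|z|)\,T_{w+z}\,dz. $$
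It turns out that they control the curvature.

\begin{pro}\label{pro:local}
Let $\Lambda\ge\rho\ge m^{1/2}$. For all $w\in\R^4$ and $\xi\in\E$ we have
$$ |\langle\xi,F_\beta\xi\rangle|\le C\Lambda^2\|\overline T_w\|^{1/2}\|\xi\|^2
+C\,\frac{\rho^3}{\Lambda}\sum_{|I|\le3}\rho^{-2|I|}\|X_I^w\xi\|^2. $$
\end{pro}

\begin{proof}
Replacing $\nabla$ by $\nabla+iw$, we may assume that $w=0$. Let
$Y_z=\sum_{j,l}\beta_{jl}z_jX_l^0$. We integrate \eqref{curl} by parts, and use
$\sum\beta_{jl}z_jz_l=0$. The result is
\begin{equation}\label{parts}
2\int\chi_\Lambda(|z|)\,\langle G_z\xi,S^z_\beta\xi\rangle\,dz
=\int\frac{\chi_\Lambda'(|z|)}{|z|}\,\langle\xi,G_zY_z\xi\rangle\,dz.
\end{equation}

We first estimate the left side. Integrating \eqref{lap} by parts and applying
Lemma~\ref{lem:green}\prt{iii}, we find
$$ \int\chi_\Lambda\,\|T_z^{1/2}G_z\xi\|^2dz
\le C\Lambda^{-2}\int_{|z|\le2\Lambda}\langle\xi,G_z\xi\rangle\,dz\le C\|\xi\|^2.
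$$
Also $\int\chi_\Lambda\|T_z^{1/2}\xi\|^2dz\le\Lambda^4\|\overline T_0\|\|\xi\|^2$.
By Lemma~\ref{lem:green}\prt{i}, the left side of \eqref{parts} is therefore
bounded by $C\Lambda^2\|\overline T_0\|^{1/2}\|\xi\|^2$.

On the right side we insert the second expression in \eqref{expand}. The terms
$|z|^{-2}Y_z$ and $|z|^{-4}(\Delta_0+m)Y_z$ are odd in $z$ and do not contribute.
The spherical mean of $-2|z|^{-4}\sum_jz_jX_j^0Y_z$ is
$$ -\tfrac12|z|^{-2}\sum_{j,l}\beta_{jl}X_j^0X_l^0=\tfrac12|z|^{-2}F_\beta. $$
Since $\int\chi_\Lambda'(|z|)|z|^{-3}dz=-2\pi^2$, the right side of
\eqref{parts} is equal to
$$ -\pi^2\langle\xi,F_\beta\xi\rangle
+\int\frac{\chi_\Lambda'(|z|)}{|z|^5}\,
\langle H_z\xi,G_zH_zY_z\xi\rangle\,dz. $$
The last integral extends over $\Lambda\le|z|\le2\Lambda$, and its scalar weight
is bounded by $C\Lambda^{-6}$. In this region $H_z\xi$ and $H_zY_z\xi$ are linear
combinations of the fixed vectors $\xi_I=\rho^{-|I|}X_I^0\xi$, $|I|\le3$. The
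coefficients are bounded by $C\Lambda\rho$ and $C\Lambda^2\rho^2$ respectively.
Finally, Lemma~\ref{lem:green}\prt{iii} and the Cauchy--Schwarz inequality give
$$ \int_{|z|\le2\Lambda}|\langle\xi_I,G_z\xi_J\rangle|\,dz
\le4\pi^2\Lambda^2\|\xi_I\|\,\|\xi_J\|. $$
So the last integral is bounded by $C\rho^3\Lambda^{-1}\sum\|\xi_I\|^2$.
\end{proof}

\subsection{Concentration and Approximate Points}

\begin{thm}\label{thm:bound}
For every $K$ there is a constant $C$ with the following property. For every
$\theta$, and every instanton satisfying \eqref{bounds}, there is an integer
$1\le q\le C$ such that
$$ \|F\|\,\max_{j,l}\bigl|e^{2\pi iq\theta_{jl}}-1\bigr|\le C. $$
\end{thm}

\begin{proof}
Let $\ell=\|F\|^{1/2}$. We may assume that $\ell$ exceeds any prescribed
constant depending on $K$, since otherwise $q=1$ will do. As $F^+$ is bounded,
we can then choose $\beta$ with $\|F_\beta\|\ge\ell^2$.

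Let $\Lambda\ge\rho\ge\ell$. By Lemma~\ref{lem:bern}, the hypothesis of
Lemma~\ref{lem:window} holds with universal constants. We also have
$\|U(s)^*F_\beta U(s)-F_\beta\|\le C\ell^3|s|$, so that \eqref{planch} gives
$$ \Bigl\|F_\beta-\int W_wF_\beta W_w\,dw\Bigr\|\le C\ell^3/\rho. $$
Let us apply Proposition~\ref{pro:local} to $\xi=W_w\zeta$, where $\zeta\in\E$
is a unit vector, and integrate over $w$ with the help of
Lemma~\ref{lem:window}. The norm of a skew-adjoint operator is its numerical
radius, and we conclude that
$$ \ell^2\le C\Lambda^2\sup_w\|\overline T_w\|^{1/2}
+C\rho^3/\Lambda+C\ell^3/\rho. $$
We choose first $\rho/\ell$ and then $\Lambda/\ell$ to be large constants, so
that the last two terms add up to at most $\ell^2/2$. Then there is a $w$ for
which the positive operator $\overline T=\overline T_w$ satisfies
$$ \|\overline T\|\ge c,\qquad \Tr\overline T^{\,3}\le C. $$
The second inequality comes from Lemma~\ref{lem:green}\prt{i}.

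Let us write $R_1,\dots,R_4$ for the unitaries attached to the standard basis of
$\Z^4$. By \eqref{shift}, conjugation by $R_j$ translates the function
$z\mapsto T_z$ by a bounded vector. The gradient of $\chi_\Lambda$ is bounded by
$C/\Lambda$, and hence $\|[\overline T,R_j]\|\le C/\ell$.

The operator $\overline T$ has at most $C$ eigenvalues above $c/2$. So its
spectrum has a gap in $[c/2,c]$ whose length is bounded below in terms of $K$.
Let $\Pi$ be the spectral projection of the part above this gap. Its rank $q$
satisfies $1\le q\le C$, and the Cauchy integral formula gives
$\|[\Pi,R_j]\|\le C/\ell$.

Let $v_j=\Pi R_j\Pi$, acting in $\Pi\HH$. The difference
$\Pi R_jR_l\Pi-v_jv_l=\Pi R_j(1-\Pi)R_l\Pi$ has norm at most $C/\ell^2$, and the
same estimate holds with $R_j^*$ in place of $R_j$. Since
$R_lR_j=e^{2\pi i\theta_{jl}}R_jR_l$, we obtain
$$ \|v_j^*v_j-1\|\le C/\ell^2,\qquad
\|v_lv_j-e^{2\pi i\theta_{jl}}v_jv_l\|\le C/\ell^2. $$
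For large $\ell$ the first inequality gives $|\det v_j|\ge1/2$. Taking
determinants in the second, we get $|e^{2\pi iq\theta_{jl}}-1|\le C/\ell^2$.
\end{proof}

The order of this estimate cannot be improved. Let $L=1$ and
$\theta=\varepsilon(e_{12}-e_{34})$, with $\varepsilon>0$ small. The basic
Heisenberg module \cite{r} has $r=\varepsilon^2$ and a constant anti-self-dual
curvature of norm $1/(2\pi\varepsilon)$. It satisfies \eqref{bounds} uniformly
in $\varepsilon$.

\section{Existence and Compactness}

From now on we fix $t_0=(\theta_0,L_0)$ with $\theta_0$ irrational, and a bundle
$\E=p\V_{t_0}^n$ with $\kappa\ge0$. For $t$ near $t_0$ let $\E_t=p_t\V_t^n$ be
the bundles given by Lemma~\ref{lem:deform}. Let $\MM_t$ be the space of gauge
orbits of instantons on $\E_t$, with the quotient topology.

\subsection{Rational Tori}

Let $\theta$ be rational. The lattice
$\{k\in\Z^4:\theta(k,\Z^4)\subseteq\Z\}$ has index $q^2$ in $\Z^4$, for some
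integer $q$. The corresponding $u_k$ span the center of $\V$, which is the
algebra of smooth functions on a flat torus $Y$ of volume $\vol/q^2$. The
algebra $\V$ consists of the smooth sections of a flat bundle of $q\times q$
matrix algebras over $Y$. Taking determinants in a fiber, we see that $q\theta$
is an integer matrix. Hence $q\to\infty$ when $\theta\to\theta_0$.

Since $H^3(Y,\Z)$ has no torsion, this bundle of algebras is
$\operatorname{End}Q$ for a hermitian vector bundle $Q$. Its flat connection
lifts to a connection on $Q$ with constant scalar curvature $F_Q$. Every bundle
over $\V$ consists of the sections of $\operatorname{Hom}(Q,V)$, for an ordinary
hermitian bundle $V$ of rank $N=qr$. Connections and gauge transformations are
those of $V$, and $F=F_V-F_Q$. The trace $\tau$ is $1/q$ times the mean value of
the fiberwise trace. The charge does not change when a constant scalar form is
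added to $F$, and so the Chern--Weil formulas give
\begin{equation}\label{disc}
2\kappa=c_1(V)^2-2N\operatorname{ch}_2(V)=2Nc_2(V)-(N-1)c_1(V)^2.
\end{equation}
The intersection form of $Y$ is even, so this charge is an integer. By
continuity the charge of $\E$ is an integer too, and all $\E_t$ with $t$ near
$t_0$ have the same charge.

We shall use two classical theorems. Let $Y$ be an abelian surface with a flat
K\"ahler metric, whose K\"ahler class is proportional to an ample class $H$.

\smallskip
(A) \emph{Donaldson} \cite{d,dk,fm,lt}. A slope polystable holomorphic bundle
over $Y$ has a hermitian connection for which $F^+$ is a constant scalar. This
identifies the moduli space of slope stable bundles of a given topological type,
homeomorphically, with the space of gauge orbits of irreducible connections of
this kind.

\smallskip
(B) \emph{Mukai} \cite{mu} \emph{and Yoshioka} \cite[Theorem~0.1]{y}. Let
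$v=(N,c_1,e)\in\Z\oplus NS(Y)\oplus\Z$ be primitive, with $N>0$ and
$c_1^2-2Ne=2\nu\ge0$. Let $H$ be general, that is, outside a certain locally
finite union of hyperplanes in the ample cone. Then the moduli space of Gieseker
semistable sheaves with Chern character $v$ is smooth, and deformation
equivalent to $\widehat Y\times\Hilb^\nu(Y)$. In particular it is not empty.

\smallskip
Here $\widehat Y$ is the dual torus. We write $\Hilb^\nu(\mathbb{T}^4)$ for the
manifold underlying the Hilbert scheme of $\nu$ points on an abelian surface. A
connection is called irreducible if only the scalars in $\G$ commute with it.

\begin{pro}\label{pro:rational}
There are parameters $t$ arbitrarily close to $t_0$ with the following
properties.

\smallskip
\prt{i} The space $\MM_t$ is not empty.

\smallskip
\prt{ii} If all instantons on $\E_t$ are irreducible, then $\MM_t$ is
homeomorphic to $\mathbb{T}^4\times\Hilb^\kappa(\mathbb{T}^4)$.
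\end{pro}

\begin{proof}
Let us take $\theta$ and $L$ rational, and so close to $t_0$ that the bundle $V$
corresponding to $\E_t$ has rank $N>\kappa+1$. Since $L$ is rational, the Hodge
operator preserves $H^2(Y,\mathbb{Q})$. We choose a non-zero rational self-dual
class $\omega$ with $c_1(V)^+\in\mathbb{Q}\,\omega$. It is a positive multiple of
the K\"ahler class of an orthogonal complex structure on $Y$. With this
structure $Y$ is an abelian surface, and $c_1(V)$ is of type $(1,1)$.

By \eqref{disc}, the Chern character of $V$ is a positive multiple of a vector
$v$ as in (B). We keep the complex structure and move $L$ by an arbitrarily
small amount, so that the K\"ahler class becomes proportional to a general ample
class. By (B), and by taking direct sums, there is a Gieseker semistable sheaf
with the Chern character of $V$.

Let $\mathcal F$ be any such sheaf. It is slope semistable. Let $V'$ be the
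double dual of the sum of its slope stable Jordan--H\"older factors. This is a
polystable bundle of rank $N$, with $c_1(V')=c_1(V)$ and $c_2(V')=c_2(V)-l$. The
integer $l\ge0$ is the length of the quotient of $V'$ by that sum. By (A) the
bundle $V'$ carries an instanton. By Lemma~\ref{lem:energy} and \eqref{disc},
its charge $\kappa-Nl$ is non-negative. Hence $l=0$. A complex bundle of rank at
least $2$ over a $4$-manifold is determined by its Chern classes, and so
$V'\cong V$ as smooth bundles. This proves \prt{i}.

Suppose that all instantons on $V$ are irreducible. Then there is only one
Jordan--H\"older factor, and $l=0$ says that $\mathcal F$ is locally free. Thus
the Gieseker semistable sheaves with this Chern character are exactly the slope
stable bundles. None of them is a direct sum, so the Chern character is
primitive. Now \prt{ii} follows from (A) and (B).
\end{proof}

\subsection{Irrational Tori}

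\begin{pro}\label{pro:proper}
Let $t_n\to t_0$, and let $\nabla^n$ be instantons on $\E_{t_n}$. Then, after
gauge transformations, a subsequence converges to an instanton on $\E$.
\end{pro}

\begin{proof}
The Chern numbers of $\E_{t_n}$ converge to those of $\E$, and an instanton has
$F^+=\tau(F)^+/r$. So \eqref{bounds} holds with one constant $K$. Since
$\theta_0$ is irrational, the numbers
$\max_{j,l}|e^{2\pi iq\theta_{jl}}-1|$ with $1\le q\le C$ are bounded away from
zero for $\theta$ near $\theta_0$. By Theorem~\ref{thm:bound} the curvatures are
bounded in norm, and by Lemma~\ref{lem:bern} so are all their derivatives.

After passing to a subsequence, Proposition~\ref{pro:gauge} gives unitary
isomorphisms $\phi_n\colon\E_{t_n}\to p'_n\V_{t_n}^N$ which carry $\nabla^n$ to a
convergent sequence. The limit is an instanton on a bundle $p'\V_{t_0}^N$ with
the Chern numbers of $\E$. This bundle is unitarily isomorphic to $\E$. We
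deform the isomorphism by Lemma~\ref{lem:deform}\prt{ii} to a convergent
sequence $v_n\colon\E_{t_n}\to p'_n\V_{t_n}^N$. Then $v_n^*\phi_n$ are the
required gauge transformations.
\end{proof}

\begin{thm}\label{thm:main}
Let $\E$ be any hermitian vector bundle over an irrational quantum $4$-torus,
with any flat metric.

\smallskip
\prt{i} The Yang--Mills functional attains its minimum, and
$$ \min\YM=\frac1r\Bigl(\sum_{j<l}|\tau(F_{jl})|^2
+\frac{8\pi^2|\kappa|}{\vol}\Bigr). $$
The minima are the connections with $F^+$ scalar if $\kappa\ge0$, and with $F^-$
scalar if $\kappa\le0$.

\smallskip
\prt{ii} The space of gauge orbits of the minima is compact.
\end{thm}

\begin{proof}
We choose the orientation so that $\kappa\ge0$. By
Proposition~\ref{pro:rational} there are instantons on $\E_{t_n}$ for a sequence
$t_n\to t_0$. By Proposition~\ref{pro:proper} there is then an instanton on
$\E$, and \prt{i} follows from Lemma~\ref{lem:energy}. The same proposition,
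with $t_n=t_0$, shows that $\MM_{t_0}$ is sequentially compact. It is second
countable, being an orbit space of a separable metrizable space. Hence it is
compact.
\end{proof}

The theorem applies in particular to all vector bundles associated to a quantum
principal bundle over an irrational $4$-torus, whatever the structure group. The
irrationality cannot be dropped. For $\theta=0$ there is no instanton with
$c_1=0$ and $c_2=1$ \cite{bvb}, and for large $c_2$ instantons can concentrate
at points \cite{dk}.

\section{The Space of Gauge Orbits}

We keep the notation of the previous section. Let $\MM$ be the space of pairs
$(t,\nabla)$ modulo gauge transformations, where $t$ is near $t_0$ and $\nabla$
is an instanton on $\E_t$. By Lemma~\ref{lem:deform}\prt{ii} gauge
transformations can be deformed with $t$. So the quotient map is open, and the
fibers of the projection $\MM\ni[t,\nabla]\mapsto t$ are the spaces $\MM_t$.

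The space $\MM$ is Hausdorff. Indeed, in the notation of \eqref{extend}, a gauge
transformation $g$ between two connections satisfies
$\delta_jg=g\tilde a_j-\tilde a'_jg$ and $\|g\|=1$. Hence gauge transformations
between two convergent sequences are bounded in $\Sch$, and a subsequence of
them converges.

We now adapt the slice construction of \cite{dk}. The multiplication operators
do not depend continuously on $\theta$ in the operator norm, and for this reason
we obtain the uniform estimates by compactness.

\begin{lem}\label{lem:chart}
Let $\nabla$ be an irreducible instanton on $\E$. Then its orbit has an open
neighborhood in $\MM$ of the form $\mathcal U\times\mathcal B$, compatible with
the projection to the parameters. Here $\mathcal U$ is a neighborhood of $t_0$
and $\mathcal B$ is a finite-dimensional open ball. This neighborhood consists
of irreducible instantons.
\end{lem}

\begin{proof}
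Let $\nabla=p\delta+a$ and $\nabla^t=p_t\delta+p_tap_t$. We mark by $t$ the
objects attached to $\nabla^t$. Let $\gau_t$ be the skew-adjoint part of $\G_t$,
and $\gau_t^0$ its subspace of elements with zero trace. We identify a $1$-form
$x$ with $\sum x_j\otimes\sigma_j\in\gau_t\otimes_\R\mathbb H$, and put
$\LL_t=\sum_jD_j^t\otimes\sigma_j^*$. Let us consider the equation
\begin{equation}\label{slice}
\LL_tx+\sum_{j<l}\bigl((F_0^t)_{jl}+[x_j,x_l]\bigr)\otimes\sigma_j^*\sigma_l=0.
\end{equation}
All its terms lie in $\gau_t^0\otimes\mathbb H$. Its real part is the Coulomb
condition $\sum_jD_j^tx_j=0$, and its imaginary part says that $\nabla^t+x$ is
an instanton.

At $t_0$ the form $F^+$ is central, and therefore $\LL\LL^*=-\Box$. By
irreducibility $\LL^*$ is injective on $\gau^0\otimes\mathbb H$. Let
$Z=\ker\LL_{t_0}$. Let $\pi$ be the orthogonal projection onto this
finite-dimensional space, for the scalar product $\operatorname{Re}\tau(x^*y)$,
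which does not depend on $t$. We claim that for $t$ near $t_0$ the map
$$ \KK_t=(\LL_t,\pi)\colon\gau_t\otimes\mathbb H\longrightarrow
(\gau_t^0\otimes\mathbb H)\oplus Z $$
is bijective, and that $|x|_1\le C|\KK_tx|_0$ with $C$ independent of $t$.

By \eqref{extend}, the operator $\LL_t$ differs from
$\sum\delta_j\otimes\sigma_j^*$ by left and right multiplications. Hence,
uniformly in $t$,
\begin{equation}\label{ell}
|x|_{s+1}\le C_s\bigl(|\LL_tx|_s+|x|_s\bigr),
\end{equation}
and the same holds for $\LL_t^*$. Suppose that $t_n\to t_0$, $|x_n|_1=1$ and
$|\KK_{t_n}x_n|_0\to0$. A subsequence converges in the norm $|\cdot|_0$. By
\eqref{ell} the limit is a non-zero element of $Z\cap\ker\pi$, which is
impossible. This proves the estimate. If $\KK_{t_n}$ is not surjective, then by
elliptic theory there are $y_n\in\gau_{t_n}^0\otimes\mathbb H$ and $\zeta_n\in Z$
with
$$ \LL_{t_n}^*y_n+p_{t_n}\zeta_np_{t_n}=0,\qquad |y_n|_0+|\zeta_n|_0=1. $$
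In the same way we obtain a non-zero limit satisfying $\LL^*y+\zeta=0$. The two
summands are orthogonal, so $\zeta=0$ and $y=0$. This contradiction proves the
claim. The same argument shows that $\Box_t$ is bijective on the elements of
$\G_t$ with zero trace, and that for these elements
\begin{equation}\label{box}
|y|_2\le C|\Box_ty|_0.
\end{equation}

The constant term of \eqref{slice} tends to zero as $t\to t_0$, and the
quadratic term is uniformly bounded by \eqref{norms}. We apply the contraction
principle in the completions. For every small $\varepsilon>0$ it gives a
neighborhood $\mathcal U$ of $t_0$ and a ball $\mathcal B\subseteq Z$ with the
following property. For $(t,\zeta)\in\mathcal U\times\mathcal B$, equation
\eqref{slice} has a unique solution $x(t,\zeta)$ with $\pi x=\zeta$ and
$|x|_1<\varepsilon$, and this solution satisfies $|x|_1\le\varepsilon/2$. By
\eqref{ell} these solutions form a bounded set in $\Sch$. By uniqueness they
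depend continuously on $(t,\zeta)$. So we have a continuous map
$\mathcal U\times\mathcal B\to\MM$.

To see that it is injective, let $g\in\G_t$ intertwine two of these connections,
$\nabla^t+x$ and $\nabla^t+x'$. Then $D_j^tg=gx_j-x'_jg$, and the Coulomb
conditions give
$$ \Box_tg=\sum_j\bigl((D_j^tg)x_j-x'_j(D_j^tg)\bigr). $$
By \eqref{box}, the traceless part $g_0$ of $g$ satisfies
$|g_0|_2\le C\varepsilon|g_0|_1$. For small $\varepsilon$ it follows that $g$ is
scalar. This proves both injectivity and irreducibility.

It remains to show that the map is open. A gauge transformation $g=e^y$, with
$y\in\gau_t^0$, changes $x$ to $gxg^{-1}-(D^tg)g^{-1}$. The Coulomb condition
for this form is an equation $\Box_ty=\sum_jD_j^tx_j+\cdots$, in which the
remaining terms vanish for $y=0$ and have order at least two in $(x,y)$. By
\eqref{box} and the contraction principle, it has a solution with
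$|y|_2\le C|\sum_jD_j^tx_j|_0$ whenever $|x|_1<\varepsilon$ and $\varepsilon$ is
small. The solution is smooth, by elliptic regularity. Now suppose that
instantons $\nabla^{t_n}+x_n$ converge to $\nabla^t+x(t,\zeta)$. Then the
corresponding $y_n$ tend to zero. So for large $n$ these instantons are gauge
equivalent to $\nabla^{t_n}+x(t_n,\zeta_n)$, with $\zeta_n\to\zeta$. Since the
quotient map is open, this completes the proof.
\end{proof}

\begin{thm}\label{thm:moduli}
Let $\E$ be a hermitian vector bundle over an irrational quantum $4$-torus, and
suppose that all minima of the Yang--Mills functional on $\E$ are irreducible.
Then their space of gauge orbits is homeomorphic to
$$ \mathbb{T}^4\times\Hilb^{|\kappa|}(\mathbb{T}^4). $$
In particular it is a closed connected manifold of dimension $4|\kappa|+4$.
\end{thm}

\begin{proof}
Again we may assume that $\kappa\ge0$. We cover the compact fiber $\MM_{t_0}$ by
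finitely many sets $\mathcal U\times\mathcal B_i'$, where each $\mathcal B_i'$
is a relatively compact open ball in a chart of Lemma~\ref{lem:chart}. By
Proposition~\ref{pro:proper}, after shrinking $\mathcal U$ these sets contain
$\MM_t$ for all $t\in\mathcal U$. So all instantons over $\mathcal U$ are
irreducible, and the projection of $\MM$ is proper over $\mathcal U$.

A proper map of Hausdorff spaces, which is locally on its source a projection
$\mathcal U\times\R^d\to\mathcal U$, is a locally trivial fiber bundle
\cite[Section~6]{si}. Hence $\MM_t$ is homeomorphic to $\MM_{t_0}$ for all $t$
near $t_0$. We now choose $t$ as in Proposition~\ref{pro:rational}.
\end{proof}

Finally, let us check that the hypothesis of this theorem is generic.

\begin{pro}
Suppose that the six numbers $\theta_{jl}$, $j<l$, are algebraically independent
over $\mathbb{Q}$. Then for almost every $L$ the following holds. On every bundle
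whose class in $K_0(\V)$ is primitive, all minima of $\YM$ are irreducible.
\end{pro}

\begin{proof}
By Elliott's formula for the Chern character \cite{e}, the group $K_0(\V)$ is
isomorphic to the group of polynomials
$$ f=n_0+\sum_{j<l}n_{jl}\theta_{jl}+n_4\operatorname{Pf}\theta $$
with integer coefficients. Here $r=f(\theta)$, and $\tau(F)/r$ is a fixed
non-zero multiple of $L\mu(f)L^\top$, where $\mu(f)$ is the antisymmetric matrix
of the logarithmic derivatives $f^{-1}\partial f/\partial\theta_{jl}$ at
$\theta$. For a non-zero antisymmetric matrix $\mu$, the form $L\mu L^\top$ is
self-dual or anti-self-dual only when $L$ lies in a proper algebraic subset. We
exclude these subsets for the countably many non-zero differences
$\mu(f)-\mu(f')$.

Suppose that a minimum on $\E$ is reducible. The elements of $\G$ commuting with
it form a *-algebra, which is finite-dimensional by ellipticity. This algebra
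contains a non-trivial projection, whose range is a bundle $\E'$ with
$0<r'<r$. The scalar form $F^+$, or $F^-$, is the same for $\E$ and $\E'$. By the
choice of $L$ we have $\mu(f)=\mu(f')$. By algebraic independence this is an
identity of rational functions. Hence $f'=(r'/r)f$, and $f$ is not primitive.
\end{proof}

\end{document}
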